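# Perfectly matched layers exist for periodic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** Perfectly matched layers (PMLs) based on complex coordinates fail in periodic media with non-analytic coefficients, and in waveguides with backward waves. We construct a layer that works in both cases. It leaves the material unchanged and alters how nearby cells are glued together. For acoustic, elastic and electromagnetic media with bounded measurable coefficients, periodic in any number of directions, the layer converges exponentially at all frequencies outside a discrete set. For junctions of periodic waveguides we also prove finite element quasi-optimality, uniformly in the layer length, and convergence of resonances without spectral pollution.

## 1. The problem and previous work

A PML [1] is a sparse absorbing layer that produces no reflection and has exponentially small truncation error. Its derivation continues the coefficients analytically in the outgoing direction. Oskooi, Zhang, Avniel and Johnson [3] showed that this breaks down in photonic crystals, and proposed slowly varying absorbers that are not perfectly matched. Backward waves cause a second failure, even in straight waveguides [4]. Whether periodic media admit a PML has remained open; see the discussion in [5].

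The best results I know of are the following.

* **Exact boundary conditions** exist for periodic waveguides [6] and, with absorption, for two-dimensional crystals [7]. They require solving operator equations at each frequency.
* **Conditions based on Bloch modes** [5, 8] also depend nonlinearly on the frequency. The stability theorem of [5] requires absorption.
* **Complex deformation of the Brillouin zone** [9, 10, 11] computes the Green function of one periodic background. It does not provide a sparse layer.
* **PML theorems for periodic structures**, such as [12], place the layer in a homogeneous region. The reflectionless lattice layer of [16] is for the constant-coefficient wave equation.
* **Backward elastic modes** can be treated by modal corrections [13] or by Hardy space infinite elements. The latter are proved to converge for a one-dimensional model [14] and have been tested numerically for elasticity [15].

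**What is new.** Theorem A gives an exponentially convergent PML for general periodic media, inside pass bands and without absorption. Band crossings, backward waves and discontinuous coefficients are allowed. Theorem B gives a fully discrete theory for waveguide junctions. It includes straight anisotropic elastic guides and heterogeneous electromagnetic guides. To my knowledge, the layer and both theorems are new.

**Related methods.** Hohage and Nannen [2] treat scalar problems in straight guides. Their idea has two parts.

1. The layer is an exact variational problem on an unbounded domain, and truncation is a conforming discretization of it.
2. The obstruction to stability lies in finitely many propagating modes. Each is given its own rotation so that the form acquires one sign. The modes occur in the proof but not in the discrete spaces.

I use the first part in Theorem B. The second resembles Lemmas 1 and 2. The orthogonal separation of variables used in [2] is unavailable and has to be replaced.

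I also borrow contour deformation from [9], rational separation of modes from [14], and the method of limit operators from [24]. Lemma 1 is in the spirit of [17, 18].

## 2. The layer and the theorems

### 2.1 Equations

Let $\lambda$ be the squared frequency, let $D$ be $\nabla$, $\operatorname{sym}\nabla$ or $\operatorname{curl}$, and put
$$s_\lambda(u,v)=\int \alpha Du\cdot\overline{Dv}-\lambda\,\beta u\cdot\bar v .$$
The coefficients $\alpha,\beta$ are bounded, measurable, Hermitian and uniformly positive definite. Physical boundaries carry homogeneous Dirichlet or Neumann conditions in the first two cases, and perfectly conducting conditions in the third.

For a piece $\omega$ of the domain, $H(\omega)$ is the closure, in the graph norm of $D$, of the restrictions of the energy space. Its subspace $H^0(\omega)$ consists of the functions whose extension by zero is in the energy space. Functionals are antilinear, and $\|u\|_\beta^2=\int\beta u\cdot\bar u$.

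For $\operatorname{Im}\lambda>0$, the problem $s_\lambda(u,\cdot)=f$ is uniquely solvable by Lax–Milgram. For $\lambda>0$, the *outgoing solution* is the local limit of the solutions at $\lambda+it$ as $t\downarrow0$.

A *periodic medium* is a Lipschitz domain in $\mathbb R^\nu$ which, with its coefficients, is invariant under translation by $e_1,\dots,e_d$. Its cell $Q$ is the part with $0<x_1,\dots,x_d<1$. We assume that $Q$ and all rectangular unions of cells are bounded Lipschitz domains. Crystals, plates and closed waveguides are examples. Put $X=H(Q)$, and identify all cells with $Q$ by translation.

### 2.2 The layer

The parameters are an integer $p\ge4$, a number $\varepsilon>0$, and functions
$$P_j(z)=\sum_{l=1}^{p-3}P_{jl}(z_1,\dots,z_{j-1})\,z_j^l\qquad(1\le j\le d),$$
where the $P_{jl}$ are Laurent polynomials. Put
$$q_j=1+\varepsilon P_j,\qquad R_j=z_j^p/q_j .$$

In the layer, every $p$-th cell index is *marked*. On sequences indexed by cells, let $(S_jy)_n=y_{n+e_j}$, and let $E_j$ multiply by the indicator of "$n_j$ is marked". Define recursively
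$$G_j=\bigl(1+\varepsilon E_jP_j(G_1,\dots,G_{j-1},S_j)\bigr)S_j. \tag{1}$$

The operators $G_1,\dots,G_{j-1}$ act only on the first $j-1$ indices. Hence all the $G_j$ commute. Since $E_jS_j^lE_j=0$ for $0<l<p$,
$$G_j^{-1}=S_j^{-1}\bigl(1-\varepsilon E_jP_j(G_1,\dots,G_{j-1},S_j)\bigr). \tag{2}$$
Thus $G_j^{\pm1}$ are banded, with bandwidth independent of the number of cells.

An ordinary field, written as the vector $U$ of its lattice translates, satisfies $U(x+e_j)=S_jU(x)$. **The layer replaces $S_j$ by $G_j$.**

To see why this is reflectionless, take $d=1$ and a Bloch wave $\varphi(x+e_1)=z\varphi(x)$ with $q(z)\neq0$. Set $y_{n+1}=zy_n$ at unmarked $n$, and $y_{n+1}=zy_n/q(z)$ at marked $n$. Then $Gy=zy$, so $U=y\varphi$ is an exact solution. The wave generates no other wave and gains the factor $R(z)$ every $p$ cells.

### 2.3 Crystals

Index the cells by $(\mathbb Z/K\mathbb Z)^d$, where $K=L+pN$. The physical box is $\{0,\dots,L-1\}^d$, and the marked indices are $L,L+p,\dots,L+(N-1)p$. A *defect* is any change of $\alpha,\beta$ in the box that respects §2.1. Let $Y=X^{L^d}$ be the space of cellwise fields on the box.

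Given $f\in Y^*$, the layer problem is to find a vector $U=(U_n)$ of fields of locally finite energy such that
$$U(x+e_j)=G_jU(x),\qquad \sum_n s_\lambda^{(n)}(U_n,V_n)=f(V|_{\rm box}) \tag{3}$$
for all such vectors $V$ with $V(x+e_j)=(G_j^*)^{-1}V(x)$. Here $s^{(n)}_\lambda$ is the integral over $Q$ with the coefficients of cell $n$.

**Theorem A.** *Every periodic medium has a set $\mathcal E\subset(0,\infty)$, finite in each compact interval, with the following property. Each positive $\lambda_0\notin\mathcal E$ is interior to a compact interval $I$ for which there are layer parameters and $\rho<1$ such that the following holds.*

*For every $L$ and every defect there is a finite set $I_0\subset I$, empty if there is no defect. For $\lambda\in I\setminus I_0$ and $f\in Y^*$, the outgoing solution $u$ exists on the box, (3) is uniquely solvable for $N\ge N_0$, and*
$$\|u-U|_{\rm box}\|_Y\le C\rho^N\|f\|.$$
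*The constants $C,N_0$ are uniform on compact subsets of $I\setminus I_0$.*

### 2.4 Waveguide junctions

Now let the domain be a bounded Lipschitz junction $\Omega_*$ with finitely many half-infinite periodic guides attached ($d=1$). The guides may differ. Each gets its own layer, and we suppress the guide index.

Assume the boundary is cylindrical near the cuts between cells; the coefficients need not be. Reflection and cutoff then give the usual trace theory. The left and right traces $(\gamma_0,\gamma_1):X\to Z^2$ are onto, and fields glue exactly when their traces agree. For curl, the traces are tangential.

Give the junction the index $-1$ and the cells the indices $0,1,2,\dots$. Mark the multiples of $p$. The trial space $V_\infty$ consists of bounded sequences $u$, and the test space $W_\infty$ of finitely supported sequences $v$, such that
$$\gamma_1u_n=(G\gamma_0u)_n\quad(n\ge-1),\qquad \gamma_0v_n=(G^*\gamma_1v)_n\quad(n\ge0).$$
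Put $\|u\|_\infty=\sup_n\|u_n\|$ and $B_\lambda(u,v)=\sum_ns_\lambda(u_n,v_n)$.

The subspaces $V_N,W_N$ consist of the sequences that vanish beyond cell $n_*=pN-1$. For finite $N$, we replace $\lambda$ by $\lambda+i$ in this last cell and call it the *lossy cell*.

For polyhedral domains, $V_{h,N},W_{h,N}$ are the corresponding finite element subspaces. We use Lagrange elements, or Nédélec elements for curl, of fixed degree. The simplicial meshes are shape-regular, periodic in the guides, and respect the cuts. The value $h=0$ means no discretization.

For $\lambda$ just above the real axis, let $\mathcal N_+(\lambda)$ be the space of restrictions to cell 0 of finite-energy solutions in the half-guide. We will show that it is the range of an operator function that continues holomorphically across the axis. A *resonance* is a $\lambda$ at which the homogeneous equation on the junction and cell 0 has a nonzero solution with $u_0\in\mathcal N_+(\lambda)$.

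**Theorem B.** *Let $\lambda_0>0$ lie outside the sets $\mathcal E$ of the guides. There are a compact interval $I$ around $\lambda_0$, layer parameters, $\rho<1$ and a complex neighbourhood $\Lambda$ of $I$, all independent of the junction, such that:*

**(a)** *The resonances are discrete in $\Lambda$.*

**(b)** *Let $I'\subset I$ be compact and free of resonances. For $\lambda\in I'$ and $f\in H(\Omega_*)^*$, the infinite layer problem $B_\lambda(U,\cdot)=f$ has a unique solution. On $\Omega_*$ it equals the outgoing solution. For $0\le h\le h_0$ and $N\ge N_0$, the problem on $V_{h,N}\times W_{h,N}$ has a unique solution, and*
$$\|U-U_{h,N}\|_\infty\le C\Bigl(\rho^N\|f\|+\inf_{y\in V_{h,N}}\|U-y\|_\infty\Bigr). \tag{4}$$
*The constants do not depend on $h$, $N$ or $\lambda\in I'$. The infimum tends to zero as $h\to0$ and $N\to\infty$ independently. For $h=0$ it is at most $C\rho^N\|f\|$.*

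**(c)** *The discrete eigenvalue problem is linear in $\lambda$. As $h\downarrow0$ and $N\to\infty$, every neighbourhood of a resonance eventually contains a discrete eigenvalue. Every compact subset of $\Lambda$ without resonances eventually contains none.*

## 3. Choice of the parameters

For $k\in\mathbb C^d$ and periodic fields, let
$$a_k(\varphi,\psi)=\int_Q\alpha D(e^{ik\cdot x}\varphi)\cdot\overline{D(e^{i\bar k\cdot x}\psi)} .$$
Let $A(k)$ be the associated operator in $L^2(Q,\beta)$. The function $a_k(\varphi,\varphi)$ is a quadratic polynomial in $k$ with real coefficients.

For real $k=\theta$, the operator is self-adjoint. Its positive spectrum consists of isolated eigenvalues of finite multiplicity, by Rellich's theorem, Korn's inequality or Weber's theorem [21].

Analytic perturbation theory [19, Ch. VII] gives finite-rank Riesz projections that are holomorphic in $k$, with values in the form domain. In a real-analytic orthonormal frame of their ranges, $A(\theta)$ is locally a real-analytic Hermitian matrix $M(\theta)$. If a normalized eigenfunction $\varphi$ has coordinates $\xi$, then
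$$(\nabla_\theta a_\theta)(\varphi,\varphi)=(\nabla M(\theta)\xi,\xi). \tag{5}$$
The terms from differentiating the frame vanish because $\varphi$ is an eigenfunction and the frame is orthonormal.

Define the set of group velocities
$$\Sigma_d(\lambda,\theta)=\{(\nabla_\theta a_\theta)(\varphi,\varphi):A(\theta)\varphi=\lambda\varphi,\ \|\varphi\|_\beta=1\}.$$
It is $2\pi$-periodic in $\theta$. With $\theta'=(\theta_1,\dots,\theta_{j-1})$, define downwards
$$\Sigma_{j-1}(\lambda,\theta')=\{v'\in\mathbb R^{j-1}:(v',0)\in\operatorname{conv}\Sigma_j(\lambda,\theta',\theta_j)\text{ for some }\theta_j\}.$$
Finally, set
$$\mathcal E=\{\lambda>0:\Sigma_0(\lambda)\ne\emptyset\}.$$
For $d=1$, these are the values at which some Bloch wave carries zero energy flux.

**Lemma 1.** *The set $\mathcal E$ is finite in every compact interval $J\subset(0,\infty)$. If $\lambda_0\notin\mathcal E$, there are real trigonometric polynomials $g_j(\theta_1,\dots,\theta_j)$, each of mean zero in $\theta_j$, and a compact interval $I$ around $\lambda_0$, such that*
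$$g(\theta)\cdot v>0\qquad\text{for all }\lambda\in I,\ \theta\in\mathbb R^d,\ v\in\Sigma_d(\lambda,\theta). \tag{6}$$

*Proof.* We use the o-minimal structure of globally subanalytic sets [20], and call its sets *definable*. They are closed under Boolean operations and projections. A definable subset of $\mathbb R$ is finite or contains an interval. Definable families of nonempty sets have definable selections. Definable curves are $C^1$ off a finite set.

By (5), the graph of $\Sigma_d$ over $J\times[0,2\pi]^d$ is a finite union of projections of compact sets given by
$$|\xi|=1,\qquad M(\theta)\xi=\lambda\xi,\qquad v=(\nabla M(\theta)\xi,\xi).$$
It is therefore compact and definable. By Carathéodory's theorem, so are the graphs of all $\Sigma_j$ and $\operatorname{conv}\Sigma_j$.

We claim that every definable curve with $v(t)\in\operatorname{conv}\Sigma_j(\lambda(t),\theta(t))$ satisfies
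$$\dot\lambda=v\cdot\dot\theta\quad\text{for all but finitely many }t. \tag{7}$$
For a curve in $\Sigma_d$, select $\xi(t)$ definably and differentiate $\lambda=(M\xi,\xi)$. The property passes to convex hulls by selecting a Carathéodory representation. It passes from $\operatorname{conv}\Sigma_j$ to $\Sigma_{j-1}$ by selecting $\theta_j(t)$, since then $v_j=0$. This proves (7).

If $\mathcal E\cap J$ contained an interval, (7) with $j=0$ and $\lambda(t)=t$ would give $1=0$. So this set is finite.

Fix $\lambda=\lambda_0\notin\mathcal E$. We construct $g_1,\dots,g_j$ inductively so that $\sum_{i\le j}g_iv_i>0$ on $\Sigma_j$. For $j=0$ there is nothing to prove. Suppose $g'=(g_1,\dots,g_{j-1})$ has been found.

*At one point.* Fix $(\theta',\theta_j)$. The image of $\operatorname{conv}\Sigma_j$ under $v\mapsto(g'\cdot v',v_j)$ is compact and convex. By induction it misses the ray $(-\infty,0]\times\{0\}$. Strict separation gives a functional $bx+sy$, with $b\ge0$, that is positive on this image. Increase $b$ slightly and divide by it. We obtain $s\in\mathbb R$ with
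$$g'\cdot v'+sv_j>0\quad\text{on }\operatorname{conv}\Sigma_j(\lambda_0,\theta',\theta_j). \tag{8}$$
This condition is convex in $s$. By compactness of the graph it persists at nearby points, also when the fibre is empty.

*On one circle.* Fix $\theta'$. A partition of unity gives a continuous periodic function $s(\theta_j)$ satisfying (8). Only finitely many $\theta_j$ have a fibre containing a vector with $v_j\ne0$. Otherwise a selection along an interval would contradict (7), with $\lambda,\theta'$ constant. Away from these finitely many points, the value of $s$ is irrelevant. We can therefore give $s$ mean zero.

*Globally.* The same function $s$ works for nearby $\theta'$. A partition of unity in $\theta'$ gives a continuous $g_j$ of mean zero in $\theta_j$. A sufficiently close Fejér mean retains both properties. This completes the induction.

By compactness, (6) extends from $\lambda_0$ to an interval. ∎

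**Lemma 2.** *There is $\eta>0$ such that $\lambda+it\notin\sigma(A(\theta+i\kappa))$ whenever $\lambda\in I$, $\theta,\kappa\in\mathbb R^d$, $0\le t\le\eta$, and $|\kappa+bg(\theta)|\le\eta b$ for some $0<b\le\eta$.*

*Proof.* Otherwise take counterexamples with $\eta_m\to0$, $\theta_m\to\theta$ and $\lambda_m\to\lambda$. By continuity of the finite-rank Riesz projections, $\lambda_m+it_m$ is eventually an eigenvalue. A subsequence of normalized eigenfunctions $\varphi_m$ converges in the form domain to an eigenfunction of $A(\theta)$ with eigenvalue $\lambda$. Let $v$ be its group velocity. Since $a_k(\varphi_m,\varphi_m)$ is a real quadratic polynomial,
$$0\le t_m=\operatorname{Im}a_{\theta_m+i\kappa_m}(\varphi_m,\varphi_m)=\kappa_m\cdot(\nabla a_{\theta_m})(\varphi_m,\varphi_m)=-b_m\bigl(g(\theta)\cdot v+o(1)\bigr).$$
This contradicts (6). ∎

**The parameters.** Let $P_j$ be twice the part of $g_j$ with positive frequencies in $\theta_j$. The mean-zero property gives $\operatorname{Re}P_j(e^{i\theta})=g_j(\theta)$. Choose $p$ so that all these frequencies are at most $p-3$.

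Introduce the coordinates
$$\zeta_j=z_j\,q_j(z)^{-1/p},\qquad\text{so that }R_j=\zeta_j^p.$$
In logarithmic coordinates this map is an $O(\varepsilon)$ perturbation of the identity. For small $\varepsilon$, the contraction principle gives a holomorphic inverse on a fixed neighbourhood of the unit torus. The inverse is triangular: $z_j$ depends only on $\zeta_1,\dots,\zeta_j$.

Let $\mathcal T_\varepsilon$ be the torus in $z$-space given by $|\zeta_1|=\dots=|\zeta_d|=1$. Its points $z=e^{i(\theta+i\kappa)}$ satisfy
$$\kappa_j=-p^{-1}\log|q_j(z)|=-(\varepsilon/p)\,g_j(\theta)+O(\varepsilon^2).$$

Call $z=e^{ik}$ a *multiplier of $\lambda$* if $\lambda\in\sigma(A(k))$. By Lemma 2 we can fix $\varepsilon>0$ so that
$$\mathcal T_{\varepsilon'}\text{ contains no multiplier of }\lambda+it\qquad(\lambda\in I,\ 0\le t\le\eta,\ 0<\varepsilon'\le\varepsilon). \tag{9}$$
For $t>0$ this also holds at $\varepsilon'=0$, by self-adjointness.

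If $z$ is not a multiplier and $f\in X^*$, there is a unique $z$-quasiperiodic field $u$ with $s_\lambda(u,v)=f(v)$ on $Q$ for all $1/\bar z$-quasiperiodic $v$. Write $u|_Q=\Gamma(z,\lambda)f$. The operator $\Gamma$ is holomorphic in $(z,\lambda)$.

## 4. Local compactness

Let $\omega$ be a bounded Lipschitz piece of the domain. Declare some of its cut faces *free*. A *cutoff* is a smooth real function that vanishes near the free faces.

**Lemma 3.** *Let $h_k\to0$, where $h_k=0$ is allowed. Let $u^k$ belong to the finite element subspace of $H(\omega)$ of mesh size $h_k$, vanish on the non-free cuts, and tend weakly to zero. Let $\mu_k$ be uniformly bounded scalar functions with $\operatorname{Re}\mu_k\ge c>0$. Suppose that*
$$\int_\omega\alpha Du^k\cdot\overline{Dv}-\mu_k\beta u^k\cdot\bar v=o(1)\|v\|$$
*uniformly for $v$ in the finite element subspace of $H^0(\omega)$. Then $\chi u^k\to0$ in $H(\omega)$ for every cutoff $\chi$.*

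*Proof.* Let $I_h$ be the canonical interpolant, or the identity if $h=0$. For a finite element function $u$ and an element $T$, the error $e=\chi u-I_h(\chi u)$ satisfies
$$\|e\|_{L^2(T)}+h_T\|\nabla e\|_{L^2(T)}\le C_\chi h_T\|u\|_{L^2(T)}. \tag{10}$$
Indeed, $e$ is unchanged if we subtract from $\chi$ its value at a point of $T$. Scaling and inverse inequalities then apply. Also $e=0$ on elements where $\chi$ vanishes.

We first show $\chi u^k\to0$ in $L^2$. For $D\ne\operatorname{curl}$ this is Rellich's theorem.

For curl, decompose $I_h(\chi u^k)=y^k+\nabla\pi^k$. Here $\pi^k$ lies in the associated Lagrange subspace of $H_0^1(\omega)$, and $y^k$ is $L^2$-orthogonal to the gradients of that subspace. By (10), $y^k$ is bounded in $H_0(\operatorname{curl})$. It is relatively compact in $L^2$, by the discrete compactness of Nédélec elements [22], or by [21] if $h=0$. Hence
$$\|y^k\|_{L^2}^2=(I_h(\chi u^k),y^k)\to0.$$
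It follows that $\nabla\pi^k-\chi u^k\to0$ in $L^2$ and, by Rellich's theorem, that $\pi^k\to0$ in $L^2$.

Test with $v=\nabla I_h(\chi\pi^k)$. This field is curl-free, and $v-\chi^2u^k\to0$ in $L^2$ by (10). Thus $\int\mu_k\chi^2\beta u^k\cdot\overline{u^k}\to0$. Taking real parts proves the claim.

In all three cases, now test with $I_h(\chi^2u^k)$. By (10) and the $L^2$ convergence for a larger cutoff, all terms other than $\int\chi^2\alpha Du^k\cdot\overline{Du^k}$ tend to zero. So that term does too. ∎

## 5. Proof of Theorem A

**Step 1: the outgoing Green operator.** For $m,n\in\mathbb Z^d$ define
$$\Gamma^\infty_{mn}(\lambda)=\frac1{(2\pi i)^d}\int_{\mathcal T_\varepsilon}z^{m-n}\,\Gamma(z,\lambda)\,\frac{dz_1}{z_1}\cdots\frac{dz_d}{z_d}.$$
By (9), this is holomorphic in a connected complex neighbourhood of $I$, which we take inside $\operatorname{Re}\lambda>0$.

At $\lambda+it$ with $\lambda\in I$ and small $t>0$, (9) and Stokes' theorem let us replace $\mathcal T_\varepsilon$ by the unit torus. The integral is then the Floquet–Bloch formula for the resolvent of the periodic medium. Thus $\Gamma^\infty$ continues that resolvent across $I$, and $\Gamma^\infty f$ solves the periodic equation with source $f$.

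**Step 2: diagonalizing the layer.** Choose $r<1$ so that, with $\mathbb A=\{r\le|\zeta|\le1/r\}$, no $z(\zeta)$ with $\zeta\in\mathbb A^d$ is a multiplier of any $\lambda\in I$. Put
$$\rho=r^p,\qquad F_j=z_j^LR_j^N=z_j^L\zeta_j^{pN}.$$

Fix $\zeta_1,\dots,\zeta_{j-1}\in\mathbb A$. For large $N$, we have $|F_j|<1$ on $|\zeta_j|=r$. On $|\zeta_j|=1/r$, we have $|F_j|>1$ and $F_j$ has winding number $K$. So $F_j-1$ has exactly $K$ zeros in $\mathbb A$. They are simple, because $\zeta_j\partial_{\zeta_j}F_j/F_j=pN+O(L)$.

Let $G$ be the $K\times K$ matrix obtained from (1) by replacing $G_1,\dots,G_{j-1}$ by the numbers $z_1,\dots,z_{j-1}$. Drop the index $j$. The recursion in §2.2 closes up around the ring when $F(z)=1$. So $G$ has $K$ distinct eigenvalues, namely these roots.

To find the spectral projections, solve $(G-z)y=\delta_n$ for $0\le n<L$, where $\delta_n$ is the unit sequence. This gives
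$$y_m=z^my_0+z^{m-n-1}\mathbf 1_{m>n}\quad(0\le m\le L),\qquad y_0=R^Ny_L .$$
Consequently, for $0\le m,n<L$,
$$\bigl((z-G)^{-1}\bigr)_{mn}=z^{m-n-1}\Bigl(\frac{F}{F-1}-\mathbf 1_{m>n}\Bigr).$$
The corresponding entry of the spectral projection at a root is $z^{m-n-1}/F'(z)$.

Apply this successively for $j=1,\dots,d$ and take tensor products. We obtain rank-one projections $\Pi(z)$, indexed by the common roots of $F_1=\dots=F_d=1$. They sum to the identity and satisfy $G_j\Pi(z)=\Pi(z)G_j=z_j\Pi(z)$.

For trial and test functions in (3), $\Pi(z)U$ is $z$-quasiperiodic and $\Pi(z)^*V$ is $1/\bar z$-quasiperiodic. Without a defect, (3) therefore splits into uniquely solvable Bloch problems. Its solution operator is $\sum_z\Pi(z)\otimes\Gamma(z,\lambda)$. Between cells $m,n$ of the box it equals
$$\Gamma^N_{mn}=\sum_{F_1=\dots=F_d=1}\Gamma(z,\lambda)\prod_j\frac{z_j^{m_j-n_j-1}}{\partial_{z_j}F_j}.$$

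**Step 3: exponential convergence.** The function
$$\Psi(\zeta)=\Gamma(z,\lambda)\prod_jz_j^{m_j-n_j-1}\frac{\partial z_j}{\partial\zeta_j}$$
is holomorphic near $\mathbb A^d$. Take residues in the order $\zeta_1,\dots,\zeta_d$. At stage $j$ only the factor $F_j-1$ contributes poles, because $F_i\ne1$ whenever $\zeta_i\in\partial\mathbb A$. This gives
$$\Gamma^N_{mn}=\frac1{(2\pi i)^d}\int_{(\partial\mathbb A)^d}\frac{\Psi(\zeta)\,d\zeta}{\prod_j(F_j-1)} .$$
On the outer circle, $(F_j-1)^{-1}=O(\rho^N)$. On the negatively oriented inner circle, it equals $-1+O(\rho^N)$. So, up to $O(\rho^N)$, the integral is that of $\Psi$ over the positively oriented torus $|\zeta_j|=r$. Moving this torus to $|\zeta_j|=1$ yields
$$\|\Gamma^N-\Gamma^\infty\|_{Y^*\to Y}\le C\rho^N\qquad(\lambda\in I). \tag{11}$$

**Step 4: the defect.** Let $\Delta(\lambda):Y\to Y^*$ represent the perturbed form minus the periodic form. Problem (3) is equivalent to the following equation for $u^N=U|_{\rm box}$:
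$$(1+\Gamma^N\Delta)u^N=\Gamma^Nf .$$
At $\lambda+it$, with $t>0$ small, the physical problem is equivalent to the same equation with $\Gamma^\infty$. In particular, $1+\Gamma^\infty\Delta$ is invertible there.

We show that $1+\Gamma^\infty\Delta$ has closed range and finite-dimensional kernel throughout the neighbourhood from Step 1. Suppose $u^k\rightharpoonup0$ in $Y$ and $(1+\Gamma^\infty\Delta)u^k\to0$. On a larger box put $y^k=-\Gamma^\infty\Delta u^k$. Then $y^k\rightharpoonup0$, and $y^k-u^k\to0$ in $Y$. Moreover, $y^k$ solves the perturbed equation with source $\Delta(y^k-u^k)\to0$. Lemma 3 gives $y^k\to0$ in $Y$, so $u^k\to0$. This is the standard criterion for the assertion.

By constancy of the index, the family is Fredholm of index zero. By the analytic Fredholm theorem [23, §XI.8], it is invertible on $I$ outside a finite set $I_0$. For $\lambda\in I\setminus I_0$, the outgoing solution is therefore $(1+\Gamma^\infty\Delta)^{-1}\Gamma^\infty f$. Estimate (11) and a Neumann series finish the proof. ∎

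## 6. Proof of Theorem B

Use the parameters of §3 in each guide, with a common interval $I$. Measure residuals by
$$\|B_\lambda u\|_*=\sup_v\frac{|B_\lambda(u,v)|}{\sum_n\|v_n\|},$$
where $v$ ranges over the relevant test space.

### Step 1: locally, the layer is the original equation

For a trial function $u$, the pair $(u_n,(Gu)_n)$ glues to a field on two adjacent cells. For $n=-1$ the pair lives on the junction and cell 0.

Let $(\psi^-,\psi^+)$ be a field in $H^0$ of this double cell. Then
$$v=\delta_n\psi^-+(G^*\delta_n)\psi^+$$
is a test function, and
$$B_\lambda(u,v)=s_\lambda(u_n,\psi^-)+s_\lambda((Gu)_n,\psi^+). \tag{12}$$
For finite $N$ we take $n<n_*$. Since $\deg P\le p-3$, the lossy cell occurs only when $n=n_*-1$. In that case the second term is $s_{\lambda+i}(u_{n_*},\psi^+)$.

These functions span the test space. Indeed, subtract a sum of them to remove all right traces. The left traces then vanish too, and the remainder is again such a sum. Likewise, the functions $(G\delta_n)\psi^-+\delta_n\psi^+$ span the finitely supported trial functions. This has three consequences.

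**(i)** The homogeneous layer equation says exactly that each pair $(u_n,(Gu)_n)$ solves the original equation.

**(ii)** Finitely supported trial and test functions can be approximated by discrete ones, by approximating each $\psi$.

**(iii)** Suppose $h_k\to0$, $\lambda_k\to\lambda$ with $\operatorname{Re}\lambda>0$, $\|B_{\lambda_k}u^k\|_*\to0$, and $u_n^k\rightharpoonup0$ for each $n$. Then $u_n^k\to0$ strongly for each $n$.

To prove (iii), apply Lemma 3 to (12). It gives $u_n^k\to0$ on the right two-thirds of each cell, and $(Gu^k)_n\to0$ on the left two-thirds. By (2), also $u_n^k\to0$ on the left two-thirds. Lemma 3 covers the junction and the lossy cell entirely, because neither touches a free face of its pair. This argument works for every $\varepsilon$.

### Step 2: outgoing and incoming cell solutions

Let $\mathcal N(\lambda)$ consist of the $u\in X$ with $s_\lambda(u,\cdot)=0$ on $H^0(Q)$. For such $u$ there are unique $\tau_0,\tau_1\in Z^*$ with
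$$s_\lambda(u,v)=\langle\tau_1,\gamma_1v\rangle-\langle\tau_0,\gamma_0v\rangle\qquad(v\in X).$$
The Cauchy data of $u$ are $C_iu=(\gamma_iu,\tau_i)\in\mathcal C=Z\times Z^*$. A pair $(u,w)$ solves the equation on a double cell exactly when $u,w\in\mathcal N$ and $C_1u=C_0w$.

Solving $(zC_0-C_1)u=c$ is a quasiperiodic problem with prescribed jumps. After lifting the trace jump, it is solved by $\Gamma(z,\lambda)$. Hence $zC_0-C_1:\mathcal N\to\mathcal C$ is invertible whenever $z\ne0$ is not a multiplier. Its inverse is holomorphic in $(z,\lambda)$ as a map into $X$.

Let $z$ be a multiplier of $\lambda+it$, with $\lambda\in I$ and $0\le t\le\eta$. Since $\deg P<p$, all solutions of $|z|^p=|1+\varepsilon'P(z)|$ have $|z|=1+O(\varepsilon')$. For our small $\varepsilon$ they therefore lie on $\mathcal T_{\varepsilon'}$. By (9), the sign of $|z|^p-|1+\varepsilon'P(z)|$ is constant for $0<\varepsilon'\le\varepsilon$. Letting $\varepsilon'\to0$ gives
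$$\text{either }\ |R(z)|<1,\ |z|\le1,\qquad\text{or }\ |R(z)|>1,\ |z|\ge1. \tag{13}$$
For $t>0$ all these inequalities are strict.

Choose a regular value $\rho<1$ of $|R|$, and a neighbourhood $\Lambda_0$ of $I$ in $\operatorname{Re}\lambda>0$, such that no multiplier of any $\lambda\in\Lambda_0$ satisfies $\rho\le|R|\le1$. Define the holomorphic function
$$\Theta(\lambda)=\frac1{2\pi i}\oint_{|R|=\rho}(zC_0-C_1)^{-1}dz .$$

The spectral decomposition theorem for linear pencils [23, §IV.1] gives the following.

* The operators $\Theta C_0$ and $C_0\Theta$ are projections. They split $\mathcal N=\mathcal N_+\oplus\mathcal N_-$ and $\mathcal C=\mathcal C_+\oplus\mathcal C_-$, with $\mathcal N_+=\operatorname{ran}\Theta$.
* Both $C_i$ respect the splittings. The maps $C_0:\mathcal N_+\to\mathcal C_+$ and $C_1:\mathcal N_-\to\mathcal C_-$ are invertible.
* The nonzero spectrum of $T_+=C_0^{-1}C_1$ on $\mathcal N_+$ consists of multipliers with $|R|<\rho$.
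* The nonzero spectrum of $T_-=C_1^{-1}C_0$ on $\mathcal N_-$ consists of reciprocals of multipliers with $|R|>1$.

No basis of modes is needed. At $\lambda+it$ with $t>0$ small, (13) shows that $T_\pm$ have spectral radius below one. A physical solution in the half-guide satisfies $u_n^+=T_+^nu_0^+$ and $u_0^-=T_-^nu_n^-$. Hence $\mathcal N_+$ is the space described in §2.4.

By (i), the homogeneous layer equation reads $(Gu^+)_n=T_+u_n^+$ and $u_n^-=T_-(Gu^-)_n$. For marked $n$ and $1\le l\le p$, this is equivalent to
$$u^+_{n+l}=T_+^l\,q(T_+)^{-1}u_n^+,\qquad u^-_{n+l}=T_-^{p-l}u^-_{n+p},\qquad u_n^-=\tilde R(T_-)u^-_{n+p}, \tag{14}$$
where $\tilde R(w)=w^pq(1/w)=1/R(1/w)$. The operator $q(T_+)$ is invertible because the zeros of $q$ are poles of $R$.

In particular, $u^+_{n+p}=R(T_+)u_n^+$. Contour integration gives
$$\|R(T_+)^N\|\le C\rho^N, \tag{15}$$
locally uniformly in $\lambda$. The operator $\tilde R(T_-)$ has spectral radius below one.

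### Step 3: three model chains

We determine the bounded homogeneous solutions on three infinite chains, for $\lambda\in\Lambda_0$.

*The bulk chain* is a layer that is infinite in both directions. Iterating (14) gives $u^+=u^-=0$.

*The junction chain* is the problem with $N=\infty$. Here (14) gives $u^-=0$. So a nonzero bounded solution exists exactly at a resonance, and it decays as in (15). If $u_{-1}=0$, then $C_0u_0=0$, and hence $u=0$.

*The end chain* is infinite to the left and ends with the lossy cell $n_*$. We claim that it has no nonzero bounded solution when $\lambda\in I$.

Define the flux of Cauchy data by $\Phi(\xi,\tau)=\operatorname{Im}\langle\tau,\xi\rangle$. For any complex $\lambda$ and $w\in\mathcal N(\lambda)$,
$$\Phi(C_1w)-\Phi(C_0w)=-\operatorname{Im}\lambda\,\|w\|_\beta^2. \tag{16}$$
Let $\lambda\in I$, let $t>0$ be small, and take $w\in\mathcal N_-(\lambda+it)$. Then (16) gives $\Phi(C_1w)\le\Phi(C_1T_-^nw)\to0$. The projection $C_0\Theta$ is continuous in $\lambda$, so $\Phi\le0$ on $\mathcal C_-(\lambda)$ as well.

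For a bounded solution on the end chain, (14) gives $u_n^+=0$ for all $n<n_*$. In the last block this uses $\deg P\le p-3$. Now apply (16) at $\lambda+i$ to the lossy cell, whose right trace is zero:
$$\|u_{n_*}\|_\beta^2=\Phi(C_1u_{n_*-1})\le0 .$$
Thus $u_{n_*}=0$ and $C_1u_{n_*-1}=0$. Since $C_1$ is injective on $\mathcal N_-$, we get $u_{n_*-1}=0$. The recursion to the left gives $u=0$.

### Step 4: a limit principle

**Lemma 4.** *Let $\lambda_k\to\lambda\in\Lambda_0$ and $h_k\to0$. Let $u^k$ be trial functions with $\|u^k\|_\infty=1$ and $\|B_{\lambda_k}u^k\|_*\to0$. Assume either that $u^k\in V_{h_k,N_k}$ with $N_k\to\infty$, allowing $N_k=\infty$, or that all $u^k$ live on the end chain. After shifts by multiples of $p$, a subsequence converges weakly on each cell to a nonzero bounded homogeneous solution on one of the three model chains.*

*Proof.* Choose $n_k$ with $\|u^k_{n_k}\|\ge1/2$. Along a subsequence, $n_k$ stays within bounded distance of the junction, stays within bounded distance of a lossy cell, or moves away from both. In the last two cases, shift by multiples of $p$. We may then assume that $n_k$ is constant.

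Take cellwise weak limits. They satisfy the trace conditions of the corresponding chain and, by (ii), its equation. If the limit were zero, (iii) would contradict $\|u^k_{n_k}\|\ge1/2$. ∎

By Lemma 4 and Step 3, the end chain has only the zero bounded solution for all $\lambda$ in a connected neighbourhood $\Lambda\subset\Lambda_0$ of $I$. This defines $\Lambda$, independently of the junction.

### Step 5: stability and solvability

Let $\Lambda'\subset\Lambda$ be compact and free of resonances. Then there are $C,h_0,N_0$ with
$$\|u\|_\infty\le C\|B_\lambda u\|_*\qquad(u\in V_{h,N},\ \lambda\in\Lambda',\ 0\le h\le h_0,\ N_0\le N\le\infty). \tag{17}$$
Otherwise Lemma 4 would produce a solution that we have excluded.

For finite $N$, stability also gives solvability. Let $\ell_0,\ell_1$ be bounded trace liftings with $\gamma_i\ell_j=\delta_{ij}$. The maps
$$u\mapsto u+\ell_1(G-S)\gamma_0u,\qquad v\mapsto v+\ell_0(G-S)^*\gamma_1v$$
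are isomorphisms from the ordinary conforming space ($\varepsilon=0$) onto the trial and test spaces.

For small $h>0$, use discrete liftings. The two spaces then have equal dimension, so (17) suffices.

For $h=0$, these maps turn $B_\lambda$ into an operator on a fixed space, continuous in $(\varepsilon,\lambda)$. By (iii), it is semi-Fredholm whenever $\operatorname{Re}\lambda>0$. At $\varepsilon=0$ and $\operatorname{Im}\lambda>0$ it is invertible by Lax–Milgram. Its index is therefore zero, and (17) again suffices.

### Step 6: conclusions

**(a)** Fix $\lambda\in\Lambda$. Choose finite-rank orthogonal projections $\Pi_k$ on $H(\Omega_*)$ that converge strongly to the identity. For some $k$, the operator $B_\lambda$ is bounded below on $\{u\in V_\infty:\Pi_ku_{-1}=0\}$. Otherwise Lemma 4 would give a nonzero bulk solution, or a nonzero junction solution with $u_{-1}=0$. Step 3 excludes both.

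Thus $B_\lambda$ is a semi-Fredholm linear pencil on $\Lambda$. Its nullity is constant in a punctured neighbourhood of each point [19, Theorem IV.5.31]. By connectedness, this constant is the same everywhere. It is zero, because just above $I$ a resonant state would extend to a finite-energy solution. So the resonances are discrete.

**(b)** For small $t>0$, the physical solution at $\lambda+it$ has $u_0\in\mathcal N_+$. Continue it from cell 0 by (14). This gives a solution $U^t$ of the infinite layer problem with the same junction part. By (17),
$$\|U^t\|_\infty\le C\|f\|,\qquad\|U^t-U^{t'}\|_\infty\le C|t-t'|\,\|f\| .$$
The limit $U$ solves the infinite layer problem, and its junction part is the outgoing solution. It is unique by (17). By (14) and (15), $\|U_n\|\le C\rho^{n/p}\|f\|$.

The truncated spaces are subspaces of the infinite ones, and the forms differ only in the lossy cell. So for $y\in V_{h,N}$, the truncated form satisfies
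$$\|B_\lambda(U_{h,N}-y)\|_*\le C\bigl(\|U-y\|_\infty+\|U_{n_*}\|\bigr).$$
With (17), this proves (4).

To bound the infimum, cut $U$ off after cell $pN'-1$ and subtract a lifting of its right trace in that cell. The result lies in $V_N$ for all $N\ge N'$, and differs from $U$ by at most $C\rho^{N'}\|f\|$. For $h=0$, take $N'=N$. For $h>0$, fix a large $N'$ and use (ii).

**(c)** Linearity is clear from the definition of $B_\lambda$. The absence of spurious eigenvalues is (17).

For the converse we argue as in [2]. Let $\lambda_*$ be a resonance. Take a small closed disc in $\Lambda$, centred at $\lambda_*$, with no resonance on its boundary. Suppose the disc contains no discrete eigenvalue along some sequence $h\to0$, $N\to\infty$. The discrete inverses are then holomorphic on the disc, and uniformly bounded on its boundary by (17). By the maximum principle they are uniformly bounded at $\lambda_*$.

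Now approximate a resonant state as in (b). This gives discrete functions whose norms stay away from zero and whose residuals at $\lambda_*$ tend to zero, a contradiction. ∎

## 7. Scope

The layer couples cells within a fixed distance; it is not a pointwise material. Its parameters are designed once per frequency interval, from the group velocity directions in (6). The proofs do not quantify $\rho$, which may approach one near $\mathcal E$, and no numerical experiments are reported.

The results concern time-harmonic problems with a bounded period cell. The finite element and resonance statements are proved for waveguide junctions only, with resonances in the neighbourhood $\Lambda$.
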